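\documentclass[a4paper,11pt]{article}

\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{algorithm}{Algorithm}

\newcommand{\ex}{\operatorname{ex}}
\newcommand{\ld}{\operatorname{load}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{Arboricity, Densest Subgraphs, and Dynamic Algorithms\\ in $\poly(\log\log n)$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a $(1+\varepsilon)$-approximate densest subgraph of an $n$-vertex graph can be maintained, under edge insertions and deletions, in $(\varepsilon^{-1}\log\log n)^{O(1)}$ expected amortized time per update. The algorithm is randomized and assumes an oblivious adversary. Its dependence on $n$ is exponentially smaller than that of the earlier algorithms. We apply it to approximate the arboricity, and to maintain an orientation whose outdegree is proportional to the \emph{current} arboricity, both in $(\log\log n)^{O(1)}$ time per update. This allows the arboricity to take the place of the $h$-index in the data structure by Lin, Soulignac, and Szwarcfiter.

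\vspace*{3mm} {\bf Keywords:} dynamic algorithms, densest subgraph, arboricity, edge orientations, $h$-index.
\end{abstract}

\section{Introduction}

We design a data structure that keeps track of the densest part of a changing graph. It maintains a $(1+\varepsilon)$-approximation of $\rho = \max_S |E(S)|/|S|$, and on request it lists a set $S$ of nearly maximum density. Each insertion or deletion of an edge takes $(\varepsilon^{-1}\log\log n)^{O(1)}$ expected amortized time (Theorem~\ref{thm:main}). Nothing is assumed about the graph.

The arboricity $\alpha$ differs from $\rho$ by less than $3/2$, and it governs the running time of the static algorithms by Chiba and Nishizeki~\cite{CN}. Their dynamic counterparts, by Eppstein and Spiro~\cite{ES} and by Lin, Soulignac, and Szwarcfiter~\cite{LSS}, are governed instead by the $h$-index when insertions and deletions are mixed. The $h$-index can be maintained in constant time~\cite{ES}, but it can be $\Theta(\sqrt{n})$ in a forest. Our result shows that following the arboricity is almost as cheap. As applications, we maintain an orientation with outdegree $O(\alpha)$, for the current value of $\alpha$, and we implement the operations of~\cite{LSS} with $\alpha + (\log\log n)^{O(1)}$ in place of $h$.

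Bhattacharya et al.~\cite{BHNT} maintain a $(4+\varepsilon)$-approximation of $\rho$ in polylogarithmic amortized time. Sawlani and Wang~\cite{SW} reach the ratio $1+\varepsilon$ in $O(\varepsilon^{-6}\log^4 n)$ worst case time. This was improved to $O(\varepsilon^{-4}\log^2 n)$ amortized time by Chekuri and Quanrud~\cite{CQ}, and to $O(\varepsilon^{-6}\log^3 n\log\rho)$ worst case time by Chekuri et al.~\cite{CCH}. The latter also maintain outdegree $O(\alpha)$, for the current $\alpha$, in $O(\log^2 n\log\alpha)$ amortized time. We know of no earlier algorithm with $o(\log n)$ update time, for any constant ratio. On the other hand, the algorithms in~\cite{CCH,CQ,SW} are deterministic, while ours is randomized and requires the updates to be independent of its random choices. Also, the exponent in our bound is large, and we make no attempt to optimize it.

Sublogarithmic bounds were recently obtained for a related problem, in which an upper bound on the arboricity is promised to hold at all times, and the outdegree is compared with that bound. Brodal and Fagerberg~\cite{BF} reduced this problem to the existence of a slowly changing sequence of orientations. Hiken and Wein~\cite{HW} broke the logarithmic barrier, a subsequent preprint~\cite{LL} obtains $O(\log\log n)$ amortized time, and another one~\cite{IL} goes down to iterated logarithms. We need a statement of this kind in which only a factor $1+\xi$ is lost in the outdegree, and we prove one in Section~\ref{sec:bf}.

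The main difficulty, however, is to remove the promise. An orientation algorithm that is doing a lot of work may be facing a dense subgraph, or it may be paying for earlier updates. To tell these situations apart, the dense subgraph has to be found, and its size can be any of $\Theta(\log n)$ powers of two. Our main idea is that a \emph{random} density threshold usually halves the number of candidate powers. This leads to a recursion of depth $O(\log\log n)$, which we arrange so that each level multiplies the cost by only $1+O(1/\log\log n)$.

Section~\ref{sec:prelim} fixes the notation. Section~\ref{sec:bf} extends the approach by Brodal and Fagerberg to nearly optimal loads and to graphs with dense parts. Section~\ref{sec:detector} presents the recursive data structure, and Section~\ref{sec:applications} derives the results announced above.

\section{Preliminaries}
\label{sec:prelim}

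Graphs are simple unless otherwise stated, $n \geq 4$ bounds their number of vertices, and $m$ is their number of edges. Write $E(S)$ for the set of edges with both ends in $S$, and $z_+$ for $\max\{z,0\}$. The \emph{density} of a nonempty set $S$ is $|E(S)|/|S|$, and $\rho(G)$ is the maximum density. By the theorem of Nash-Williams~\cite{NW}, the arboricity is $\alpha(G) = \max_{|S|>1} \lceil |E(S)|/(|S|-1)\rceil$, so
\begin{equation}\label{eq:arb}
 \rho(G) \leq \alpha(G) < \rho(G) + 3/2 .
\end{equation}

An \emph{update} inserts or deletes one edge. Update sequences start from a graph with no edges, and $G_t$ is the graph at \emph{time} $t$, that is, after $t$ updates. A reinserted edge counts as a new edge, so the \emph{lifetime} of an edge is an interval of times. The sequence is fixed in advance but revealed online. We use a RAM with words of $O(\log n)$ bits that draws uniform random integers in constant time, and we locate edges by hashing.

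For $x \geq 0$, the \emph{excess} of $G$ is
\[
 \ex_G(x) = \max_{S \subseteq V(G)} \big(|E(S)| - x|S|\big),
\]
where $S$ may be empty. We abbreviate $\ex_{G_t}$ as $\ex_t$. The excess lies between $0$ and $m$, is nonincreasing in $x$, and changes by at most $1$ in an update. Also, $\rho(G) \leq x + \ex_G(x)$. Since $|E(S)|$ is supermodular, there is a unique largest maximizer, which we call the \emph{$x$-core}. An edge is \emph{$x$-inner} if both its ends are in the $x$-core, and \emph{$x$-outer} otherwise. The next lemma collects standard facts about parametric cuts (cf.~\cite{GGT}).

\begin{lemma}\label{lem:core}
 (a) If $S$ is the $x$-core, then every set $U$ contains at most $x|U \setminus S|$ $x$-outer edges.

 (b) Let $\nu(x)$ count the events in which a vertex enters or leaves the $x$-core during $M$ updates. Then $\int_0^\infty \nu(x)\,dx = M$, and edges switch between $x$-inner and $x$-outer at most $x\nu(x)$ times.
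\end{lemma}

\begin{proof}
 The edges in (a) belong to $E(U \cup S) \setminus E(S)$, so (a) holds because $S$ is a maximizer.

 For (b), by symmetry it is enough to consider one insertion. Let $F$ and $F'$ be the maximized functions before and after it, with cores $S$ and $S'$. Then
 \[
  F'(S \cup S') - F'(S') \geq F(S \cup S') - F(S') \geq F(S) - F(S \cap S') \geq 0,
 \]
 thus $S \subseteq S'$. Except at finitely many points, the derivative of the excess is minus the size of the core. Hence, the integral of this size is $m$, and the integral of $|S' \setminus S|$ is $1$. Finally, $F(S') \leq F(S)$ says that at most $x|S' \setminus S|$ old edges become inner.
\end{proof}

The following result is used as a subroutine on a very small fraction of the updates. By rebuilding whenever the number of vertices in use doubles, we may regard its time bound as an amortized bound that includes the initialization.

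\begin{theorem}[\cite{SW}]\label{thm:sw}
 There is a deterministic algorithm that maintains a number between $(1-\varepsilon)\rho(G)$ and $\rho(G)$ in $O(\varepsilon^{-6}\log^4 n)$ time per update. It can list a set $S$ of density at least $(1-\varepsilon)\rho(G)$ in $O(|S| + \log n)$ time.
\end{theorem}

\section{Revisiting the Approach by Brodal and Fagerberg}
\label{sec:bf}

The approach in~\cite{BF} has two parts. First, one shows that a slowly changing sequence of orientations exists. Then, a local rule is analyzed by measuring its distance to that sequence. We follow the same plan with fractional orientations, and we obtain the first part by duality from a lemma about weights on the time axis.

A \emph{weighting} is a nonnegative function $\sigma$ on $\{0, \ldots, T-1\}$. Write $\sigma(I)$ for its sum over $I$, and $|\sigma|$ for its total. Say that $\sigma$ \emph{covers} $\mu$ if $\sigma(I) \geq \mu(I) - 1$ for every interval $I$. Two weightings that cover the same $\mu$ can have disjoint supports. The lemma rearranges each of them, without looking at the other, so that they overlap. Its proof maps weight to the heights at which it leaves a path in a binary tree, a device that was used for private learning by Kaplan et al.~\cite{KLMNS}.

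\begin{lemma}\label{lem:sync}
 Let $T = 2^{2^a}$ for an integer $a \geq 1$, let $\beta \geq 8$, and let $B = 10a^2\beta^2$. One can associate with every weighting $\sigma$ a weighting $\sigma^*$, with $|\sigma^*| \leq (1+1/\beta)|\sigma|$, so that the following holds. If $\sigma_1$ and $\sigma_2$ cover a weighting $\mu$ that vanishes outside an interval $I$, then
 \[
  \sum_{t \in I}\min\{\sigma_1^*(t), \sigma_2^*(t)\} \geq (1-3/\beta)|\mu| - (B+1).
 \]
\end{lemma}

\begin{proof}
 Consider any rooted forest with nonnegative weights $\pi$ on its leaves, and let $\pi(x)$ be the total weight under a node $x$. For $A > 0$, define the \emph{surplus}
 \[
  [\pi, A](x) = (\pi(x) - A)_+ - \sum_{y \text{ child of } x}(\pi(y) - A)_+ .
 \]
 The surpluses in the subtree of $x$ add up to $(\pi(x) - A)_+$. If $x$ is not a leaf, then its surplus equals $\big(\sum_y \min\{\pi(y), A\} - A\big)_+$. In particular, surpluses are nonnegative. Moreover, if two children of $x$ have weights at least $m_1 - 1$ and $m_2 - 1$, then
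 \begin{equation}\label{eq:surplus}
  [\pi, A](x) \geq \big(\min\{m_1, A+1\} + \min\{m_2, A+1\} - (A+1)\big)_+ - 1 .
 \end{equation}

 \emph{Construction of $\sigma^*$.} Take the binary tree of the dyadic intervals of times, with its leaves at height $0$. Write $\bar{x}$ for the sibling of $x$, and let $w = [\sigma, B]$. Each node $x$ \emph{deposits} $(w(x) - \beta)_+$ at the first time of its right half, or at its only time if it is a leaf. Also, each nonroot node $x$ with $\sigma(x) \geq B$ receives the \emph{credit} $\min\{\sigma(\bar{x}), \beta+1\}$. Call this credit $\pi_R(x)$ or $\pi_L(x)$, according to whether $\bar{x}$ is to the right or to the left of $x$. The other values of $\pi_R$ and $\pi_L$ are $0$.

 The deposit of $x$ plus the credits of its children is at most $(1+1/\beta)w(x)$. This is clear if no child has weight at least $B$. If exactly one has, then $w(x)$ is the weight of the other child, and the sum is $(w(x)-\beta)_+ + \min\{w(x), \beta+1\}$. If both have, then $w(x) = B$ and the sum is $B + \beta + 2$.

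 A dyadic interval $J$ of the heights $\{0, \ldots, 2^a-1\}$ and a node $z$ of height $\max J$ define a \emph{cluster} $(z,J)$, formed by the nodes of the subtree of $z$ whose heights are in $J$. Ordered by inclusion, the clusters form a rooted forest whose leaves are the nonroot nodes of the binary tree. Each cluster deposits $[\pi_R, a\beta](z,J)$ at the last time of $z$, and $[\pi_L, a\beta](z,J)$ at the first time of $z$. Let $\sigma^*$ be the sum of all the deposits. The clusters deposit no more than the total credit, so $|\sigma^*| \leq (1+1/\beta)|\sigma|$.

 \emph{The overlap.} Using only $\mu$, we define \emph{shares} of certain deposits. Each positive share is located in $I$, and it is at most the corresponding deposit for every $\sigma$ that covers $\mu$. It then suffices to bound the sum of the shares from below.

 Call a node $x$ \emph{heavy} if $\mu(x) \geq B+1$, which implies $\sigma(x) \geq B$. Let $q \leq |\mu|/B$ be the number of heavy nodes with no heavy child, and let $w' = [\mu, B+1]$. The share of $x$ is $(w'(x) - \beta - 1)_+$. It is at most the deposit of $x$, because $w \geq w'-1$; this follows from~(\ref{eq:surplus}), or directly for a leaf. If the share is positive, then $\mu$ is positive on both halves of $x$, or on $x$ if it is a leaf, so the deposit is located in $I$.

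 Give each heavy nonroot node $y$ the value $\phi(y) = \min\{\mu(\bar{y}), \beta\}$. If $x$ has a heavy child $y$, then $\phi(y) = \min\{w'(x), \beta\}$, so the share of $x$ plus $\phi(y)$ is at least $(1-1/\beta)w'(x)$. Nodes that are not heavy have $w' = 0$. Therefore, the shares of the nodes and the values $\phi$ add up to at least
 \begin{equation}\label{eq:first}
  (1-1/\beta)(|\mu| - B - 1) - q(\beta+1).
 \end{equation}

 It remains to turn the values $\phi$ into shares of clusters. Partition the heavy nonroot nodes into at most $q$ vertical paths. Fix one path, and keep $\phi$ only on the nodes whose sibling is to the right; the other side is symmetric. The nodes that contain the last time in the support of $\mu$ now have $\phi = 0$, and they form a top part of the path. Remove them, call $P$ the remaining path, and regard $\phi$ as a function of the height. The last time of every node of $P$ is in $I$.

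 For every subpath $P'$ of $P$ we have $\pi_R(P') \geq \phi(P') - 1$. Indeed, the right siblings along $P'$ are consecutive intervals of times. Suppose that $j$ of them have $\sigma$-weight greater than $\beta+1$. Each of these contributes at least $1$ more to $\pi_R$ than to $\phi$. The others form at most $j+1$ intervals, and on each interval $\pi_R$ falls short by at most $1$.

 Let $J$ be a dyadic interval of heights of $P$, and $z$ be the node of $P$ at height $\max J$. Give the cluster $(z,J)$ the share $\big([\phi, a\beta+1](J) - 1\big)_+$, where the surplus is taken in the binary tree of dyadic intervals of heights. The share is $0$ if $|J| = 1$. Otherwise, the two halves of the subpath lie in different children of $(z,J)$, so the share is at most the deposit by~(\ref{eq:surplus}). Different paths use different clusters.

 The heights of $P$ split into at most $2a$ dyadic intervals, so these surpluses add up to at least $\phi(P) - 2a(a\beta+1)$. For each of the $a$ possible lengths of $J$, at most $\phi(P)/(a\beta)$ of them are positive. Thus, the shares add up to at least $(1-1/\beta)\phi(P) - 4a^2\beta$. Summing over both sides of all the paths and using~(\ref{eq:first}), the total of all the shares is at least
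 \[
  (1-2/\beta)|\mu| - (B+1) - 10a^2\beta q \geq (1-3/\beta)|\mu| - (B+1). \qedhere
 \]
\end{proof}

In the next lemma each edge $e$ has a weight $c_e > 0$, loops and parallel edges are allowed, and many edges may change at once. A \emph{fractional orientation} gives the two ends of each edge $e = uv$ nonnegative fractions with $y(e,u) + y(e,v) = 1$. The \emph{load} of a vertex is the weighted sum of its fractions. The \emph{variation} of a sequence of fractional orientations is the sum of $c_e|y_t(e,u) - y_{t-1}(e,u)|$, over all the edges $e$ and consecutive times in their lifetimes.

\begin{lemma}\label{lem:offline}
 Consider edges of total weight $W$, with lifetimes in $\{0, \ldots, T-1\}$ and $T \geq 4$. Suppose that, at each time, each set $U$ contains edges of weight at most $x|U|$. For every $0 < \xi \leq 1$, there is a sequence of fractional orientations with loads at most $(1+\xi)x$ and variation $O\big((\xi^{-1}\log\log T)^2\, W\big)$.
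\end{lemma}

\begin{proof}
 Round $T$ up to the form $2^{2^a}$, and let $\beta = 8/\xi$. Minimizing the variation is a linear program. Give a multiplier $\sigma_v(t) \geq 0$ to the load constraint of $v$ at time $t$. By duality, the optimum is the supremum over the multipliers of
 \begin{equation}\label{eq:dual}
  \sum_e c_e\,\mathrm{opt}_e - (1+\xi)x\sum_v|\sigma_v| .
 \end{equation}
 Here, for $e = uv$ with lifetime $I_e$, $\mathrm{opt}_e$ is the minimum over $y\colon I_e \to [0,1]$ of
 \[
  \sum_t |y(t) - y(t-1)| + \sum_t\big(\sigma_u(t)y(t) + \sigma_v(t)(1-y(t))\big).
 \]
 Consider the same minimum for each prefix of $I_e$, and let $\mu_e(t) \geq 0$ be its increase when $t$ is added to the prefix. Then $|\mu_e| = \mathrm{opt}_e$. Both $\sigma_u$ and $\sigma_v$ cover $\mu_e$, because a solution for a prefix can be extended by moving the whole edge to one end, at cost at most $1$, and leaving it there.

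 For any nonnegative values $z_v$, the edges present at a given time satisfy
 \[
  \sum_{e = uv}c_e\min\{z_u, z_v\} \leq x\sum_v z_v .
 \]
 This inequality, familiar from~\cite{Charikar,CN}, follows by applying the hypothesis to $\{v \mid z_v > r\}$ and integrating over $r$. Use it with $z_v = \sigma_v^*(t)$ and sum over $t$. By Lemma~\ref{lem:sync},
 \[
  (1-3/\beta)\sum_e c_e\,\mathrm{opt}_e \leq (B+1)W + (1+1/\beta)x\sum_v|\sigma_v| .
 \]
 Since $(1+1/\beta)/(1-3/\beta) \leq 1+\xi$, the value of~(\ref{eq:dual}) is at most $2(B+1)W$.
\end{proof}

We now describe the local rule, for unweighted simple graphs. Fix $\Delta > 0$, $0 < \eta < 1/4$, $\lambda = \eta\Delta$, a \emph{threshold} $\theta \in [4\lambda, \Delta]$, and an integer $b \geq 4/\eta$ such that $b\theta$ and $b\lambda$ are integers. A \emph{balancer} represents each edge by $b$ \emph{tokens}, each of them held by one end of the edge. The tokens of a new edge are placed arbitrarily. Let $\ld(v)$ be the number of tokens held by $v$, divided by $b$. The \emph{overload} is
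\[
 X = \sum_v(\ld(v) - \theta)_+ .
\]
Since $|E(S)| \leq \sum_{v \in S}\ld(v)$, we have $\ex_G(\theta) \leq X \leq m$.

When $X > 0$, the balancer can be asked to make a \emph{move}. It picks $v$ with probability proportional to $(\ld(v) - \theta)_+$, picks uniformly one of the edges that have a token at $v$, and sends one such token to the other end. With an array of edges for each vertex, and an array that lists each $v$ exactly $b(\ld(v)-\theta)_+$ times, a move takes $O(1)$ time and an update takes $O(b)$ time. Only insertions increase $X$, each by at most $1$.

Say that the balancer is \emph{loose} when $X \geq (2/\eta)\ex_G(\theta - 4\lambda)$. The algorithm has no way to test this condition. The next lemma says that moves make progress when it holds, and do almost no harm when it does not.

\begin{lemma}\label{lem:balancer}
 For every sequence of $M \leq 2n^2$ updates and every $0 < \zeta \leq 1$, there is a potential $\Psi \geq 0$, initially $0$, that depends on the time and the positions of the tokens, such that:
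 \begin{itemize}
  \item the updates increase $\Psi$ by at most $M\,(b\,\zeta^{-1}\log\log n)^{O(1)}$ in total, and
  \item the expected decrease of $\Psi$ in a move is at least $-\zeta$, and it is at least $\eta/2 - \zeta$ if the balancer is loose.
 \end{itemize}
\end{lemma}

\begin{proof}
 By Lemma~\ref{lem:core}, some $x \in [\theta-3\lambda, \theta-2\lambda]$ has $\nu(x) \leq M/\lambda$. At each time, remove the $x$-inner edges and add a loop of weight $x$ at each vertex of the $x$-core. An edge or loop that reappears counts as new. By Lemma~\ref{lem:core}, the resulting sequence satisfies the hypothesis of Lemma~\ref{lem:offline}, with $W \leq M + 2x\nu(x) \leq 3M/\eta$. Apply that lemma with $\xi = \zeta/(b+1) \leq \eta/4$.

 Let $y$ be the resulting orientation at the current time, and $y(v)$ be the load that the outer edges put on $v$. Then $y(v) \leq (1+\xi)x$ for every $v$. Because of the loops, $y(v) \leq \xi x$ when $v$ is in the core. If $i(e,v)$ is the number of tokens of $e$ held by $v$, define
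 \[
  \Psi = \frac12\sum_{e = uv \text{ outer}}\Big(i(e,v) + \frac12 - (b+1)y(e,v)\Big)^2 .
 \]
 Each term is the same for both ends of $e$. It is $O(b^2)$, and so is its derivative with respect to $y(e,v)$. The first claim follows from the bounds on $W$ and on the variation.

 Sending a token of $e$ away from $v$ decreases $\Psi$ by $i(e,v) - (b+1)y(e,v)$ if $e$ is outer, and by $0$ otherwise. Suppose that $v$ is picked. Write $L = \ld(v) > \theta$, and let $L'$ be the part of $L$ due to inner edges. The number of edges to choose from is between $L$ and $bL$, and their decreases add up to at least $b(L - L') - (b+1)y(v)$.

 If $v$ is not in the core, then $L' = 0$ and $(b+1)y(v) \leq b(x + \lambda) \leq b(1-\eta)L$, so the mean decrease is at least $\eta$. If $v$ is in the core, then $(b+1)y(v) \leq \zeta L$, so the mean decrease is at least $1 - L'/L - \zeta$. In both cases it is at least $-\zeta$, and at least $\eta - \zeta - L'/L$.

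 Vertex $v$ is picked with probability at most $L/X$. Hence, the expected decrease is at least $\eta - \zeta - |E(S)|/X$, where $S$ is the core. Finally,
 \[
  \ex_G(\theta - 4\lambda) \geq \ex_G(x) + \lambda|S| \geq \eta\big(\ex_G(x) + x|S|\big) = \eta|E(S)|,
 \]
 so $|E(S)|/X \leq \eta/2$ when the balancer is loose.
\end{proof}

\section{The Detector Data Structure}
\label{sec:detector}

In this section we compare $\rho(G)$ with one fixed number $\Delta$. Assume that $1/\varepsilon \geq 10$ is an integer and that $\Delta$ is a positive multiple of $\varepsilon$. Let $Q_s = 2^{2^s}$, let $s_*$ be the least $s$ with $Q_s \geq 2n^2/\varepsilon^2$, and let
\[
 p = \max\{s_*, 1/\varepsilon\} = O(\varepsilon^{-1} + \log\log n).
\]
We write $\poly$ for any quantity bounded by a fixed polynomial in $p$, independently of $\Delta$. The other parameters are
\[
 \eta = \frac{\varepsilon}{6p^5}, \qquad \lambda = \eta\Delta, \qquad b = \frac{4}{\varepsilon\eta}, \qquad k = \frac1\eta, \qquad C = \frac2\eta, \qquad \delta = \frac{\varepsilon}{3(8C)^4} .
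\]
For $0 \leq s \leq s_*$, let $\Theta_s = (1 - \varepsilon + s\varepsilon/p)\Delta$. These numbers are multiples of $\lambda$ in $[(1-\varepsilon)\Delta, \Delta]$, and $\Theta_s - \Theta_{s-1} = 6p^4\lambda$. Note that $b\lambda$ is an integer.

A \emph{detector} of \emph{order} $s \in \{1, \ldots, s_*\}$ and \emph{tolerance} $f > 0$ accepts at most $\min\{Q_sf, 2n^2\}$ updates. After each of them, it gives one of two answers:
\begin{itemize}
 \item \texttt{dense}, in which case it can list a \emph{witness}, that is, a set of density at least $(1-3\varepsilon)\Delta$; or
 \item \texttt{sparse}, in which case $\ex_G(\Theta_s) < f$.
\end{itemize}
Before the first update, the answer is \texttt{sparse}. Answers are always correct, and only the running time is random. Thus, a detector of order $s$ may ignore a dense part that is smaller than a $1/Q_s$ fraction of its maximum input. It is built from detectors of order $s-1$, for which this fraction is $1/\sqrt{Q_s}$.

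\paragraph{Tracks and epochs.} A \emph{track} consists of a balancer, a kernel, and a helper. The threshold $\theta$ of the balancer is a multiple of $\lambda$ with $\Theta_{s-1} + 4\lambda \leq \theta \leq \Theta_s - 2\lambda$. The kernel and the helper are created anew in each \emph{epoch}.

An epoch that begins at time $t_0$ records the current overload $Z = X$. Its \emph{window} is the set of times $t_0, \ldots, t_0 + \lfloor\delta Z\rfloor$. The epoch \emph{expires} when the balancer processes the first update beyond the window, and it is \emph{aborted} if $X < Z/2$ before that. In both cases a new epoch begins at once. So, $Z/2 \leq X \leq 2Z$ throughout an epoch. The first epoch begins at time $0$.

\paragraph{The kernel.} The kernel is a small set of edges that preserves the dense part of $G$ during the window. It is computed by the push-relabel method~\cite{GT} with bounded labels, as in the local flow algorithm of~\cite{HRW}.

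The computation uses its own copy of the tokens, which agrees with the balancer when the epoch begins. This copy ignores the moves of the balancer. It also ignores deletions, so deleted edges keep their tokens. All the vertices start with label $0$, and the tokens of an inserted edge are placed at an end of minimum label. Algorithm~\ref{alg:kernel} is run at the beginning of the epoch and after each insertion.

\begin{algorithm}\label{alg:kernel}
 Update of the labels.
 \begin{enumerate}
  \item While some vertex $v$ has label less than $2k$ and load greater than $\theta + \lambda$:
  \item\hspace*{5mm}If $v$ holds a token of an edge whose other end has a smaller label, send it there.
  \item\hspace*{5mm}Otherwise, increase the label of $v$ by $1$.
 \end{enumerate}
\end{algorithm}

Let $V_i$ be the set of vertices with label at least $i$. The \emph{kernel} $H$ is the set of edges that have had a token in $V_k$ at some moment of the epoch, and $H_t$ is the graph formed by those that are still present at time $t$. Say that the kernel is \emph{full} when
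\[
 |H| > \delta^2Z + D/\varepsilon,
\]
where $D$ is the number of deletions since the epoch began.

\begin{lemma}\label{lem:kernel}
 The kernel is maintained during an epoch in $\poly\cdot(Z+1)$ time. At each time $t$ of the epoch:
 \begin{itemize}
  \item[(a)] $\ex_{H_t}(\theta+\lambda) \geq \ex_t(\theta + 2\lambda)$, and
  \item[(b)] if the kernel is full, then some $V_i$ is a witness, and $i$ can be found in $O(k)$ time.
 \end{itemize}
\end{lemma}

\begin{proof}
 Three properties are preserved by Algorithm~\ref{alg:kernel} and by insertions. An edge with a token in $V_i$ has both ends in $V_{i-1}$. Every vertex of $V_1$ has load at least $\theta + \lambda$. Finally, $\sum_v(\ld(v) - \theta)_+$ is at most $Z$ plus the number of insertions. In particular, $|V_1| \leq 2Z/\lambda$.

 Consider the final set $V_1$. Its load at the beginning of the epoch was at most $\theta|V_1| + Z \leq 3Z/\eta$. Only vertices of $V_1$ send tokens, so every edge that is examined either had a token in $V_1$ at the beginning or was inserted later. There are $O(bZ/\eta)$ such edges. Each of their tokens is sent at most $2k$ times, because the labels of its successive senders increase strictly. An edge that $v$ cannot use need not be examined again by $v$ until the label of $v$ changes. This proves the time bound.

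 For (a), let $R$ attain $\ex_t(\theta+2\lambda)$, and write $R_i = R \cap V_i$ and $c = \theta + \lambda$. Choose $k < i \leq 2k$ with $|R_{i-1} \setminus R_i| \leq |R|/k$. The vertices outside $V_i$ have load at most $c$. Hence, at least $|E(R)| - c|R \setminus R_i|$ edges of $G_t[R]$ have a token in $R_i$. These edges belong to $H_t$ and lie inside $R_{i-1}$. As $c/k \leq \lambda$,
 \[
  \ex_{H_t}(c) \geq |E(R)| - c|R \setminus R_i| - c|R_{i-1}| \geq |E(R)| - (c + \lambda)|R| .
 \]

 For (b), let $i \geq 1$ be the first index such that $\theta|V_i| \leq |H|$ or $|V_i| \leq (1+\varepsilon)|V_{i+1}|$. We have $\theta|V_1| \leq 2|H|/(\eta\delta^2)$, while $(1+\varepsilon)^{k-2} \geq 2^{6p^5-1} \geq 2/(\eta\delta^2)$. Therefore $i \leq k-1$, and $V_i$ contains both ends of every edge of $H$. Recall that $D < \varepsilon|H|$. If $\theta|V_i| \leq |H|$, then $V_i$ contains at least $|H| - D \geq (1-\varepsilon)\theta|V_i|$ edges of $G_t$. Otherwise, at least $\theta|V_{i+1}| \geq (1-\varepsilon)\theta|V_i|$ edges have a token in $V_{i+1}$. All of them lie inside $V_i$, and at most $D < \varepsilon\theta|V_i|$ have been deleted. In both cases the density of $V_i$ is at least $(1-2\varepsilon)\theta \geq (1-3\varepsilon)\Delta$.
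\end{proof}

When an epoch begins, the copy of the tokens is corrected only on the edges touched during the previous epoch. This adds $O(1)$ time to each move and $O(b)$ time to each update, and at most a constant factor to the time of the kernel.

\paragraph{The helper.} The helper is an algorithm that reads updates from a queue. At each time $t$ at which the kernel is not full, we append to the queue the updates that turn the last graph described by the queue into $H_t$. The helper runs only when we allow it to. It is \emph{idle} when it has processed its whole queue.

The \emph{complete input} of the helper is the sequence that it would receive if the epoch were not aborted. Since the kernel ignores the moves, this sequence is determined by the updates of $G$ and the state at the beginning of the epoch. If the window contains $D$ deletions after $t_0$, then $D \leq \delta Z$ and the complete input has
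\begin{equation}\label{eq:input}
 \text{at most $D$ deletions} \quad\text{and}\quad \text{at most $\delta^2Z + D/\varepsilon$ insertions.}
\end{equation}
Its length is thus at most $3\delta Z/\varepsilon \leq Z \leq n^2$. A helper is created when it reads its first update, and it uses fresh random bits. Every structure creates the record of a vertex only when it first meets that vertex.

\paragraph{Detectors of small order.} Suppose that $Q_s \leq (8C)^4$, which includes the case $s = 1$. The detector has one track, with no helper, and makes no moves. It answers \texttt{dense} if the kernel is full, and \texttt{sparse} otherwise. The latter answer is correct because $Z \leq Q_sf$, so Lemma~\ref{lem:kernel} gives
\[
 \ex_t(\Theta_s) \leq |H| \leq 2\delta Z/\varepsilon < f .
\]

\paragraph{Detectors of large order.} Suppose now that $Q_s > (8C)^4$. Cut $[\Theta_{s-1}, \Theta_s]$ into $p^4$ \emph{slots} of length $6\lambda$, and divide them, from left to right, into $p$ groups of $p^3$ slots. The detector has $p$ tracks. Track $i$ picks a slot $[\theta_i^-, \theta_i^+]$ of the $i$-th group, uniformly and independently, and uses the threshold
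\[
 \theta_i = \theta_i^- + 4\lambda = \theta_i^+ - 2\lambda .
\]
We use the subscript $i$ also for its values $X$ and $Z$.

For $i < p$, the helper of track $i$ is a detector of order $s-1$ and tolerance $Z_i/Q_{s-1}$. The helper of track $p$ is the algorithm of Theorem~\ref{thm:sw}. It answers \texttt{dense} if its estimate is at least $(1-2\varepsilon)\Delta$, in which case it can list a witness. Otherwise it answers \texttt{sparse}, and its graph has $\rho \leq (1-\varepsilon)\Delta$.

A \emph{step} of a detector consists of $O(1)$ operations of its own, together with at most one step of one helper. A step of the algorithm of Theorem~\ref{thm:sw} is one operation. So, a step takes $O(s)$ time.

\begin{algorithm}\label{alg:detector}
 Processing of an update by a detector of large order. It stops as soon as it answers.
 \begin{enumerate}
  \item Pass the update to every track.
  \item\label{it:check} If some kernel is full, answer \texttt{dense}. If some $X_i < f$, answer \texttt{sparse}.
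  \item\label{it:help} Repeat $p^2$ times:
  \begin{enumerate}
   \item If all the helpers are idle with answer \texttt{sparse}, answer \texttt{sparse}. Otherwise, take the first helper for which this fails.
   \item If this helper is idle, answer \texttt{dense}. Otherwise, run one step of it.
  \end{enumerate}
  \item\label{it:move} Make one move in every balancer, abort epochs as required, and go to Line~\ref{it:check}.
 \end{enumerate}
\end{algorithm}

The answers in Line~\ref{it:check} are correct by Lemma~\ref{lem:kernel}(b) and because $\ex_t(\Theta_s) \leq X_i$. In Line~\ref{it:help} no kernel is full, so the graph of an idle helper is $H_t$, and its witnesses are witnesses for $G_t$. If the helper of track $p$ is idle with answer \texttt{sparse}, then $\ex_{H_t}(\theta_p + \lambda) = 0$, and $\ex_t(\Theta_s) = 0$ by Lemma~\ref{lem:kernel}(a). Hence, every answer is correct. A witness $S$ is listed in $O(|S| + \log n) + \poly$ time, by following the helpers down to the structure that found it.

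\paragraph{The running time.} By~(\ref{eq:input}), a helper may receive $1/\varepsilon$ insertions for each deletion. This factor does not accumulate along the recursion, because these insertions generate almost no updates at the next level. To express this, define the \emph{size} of an update sequence as its number of deletions plus $p^{-2}$ times its number of insertions.

\begin{theorem}\label{thm:detector}
 A detector processes any fixed sequence of $M$ updates in $\poly\cdot M$ expected time.
\end{theorem}

\begin{proof}
 We show that a detector of order $s$ takes at most $T_sw$ expected steps on a sequence of size $w$, where $T_s = \poly$ for small orders and
 \begin{equation}\label{eq:rec}
  T_s = (1 + O(1/p))\,T_{s-1} + \poly
 \end{equation}
 for large orders. Since $s \leq p$ and $M/p^2 \leq w \leq M$, the theorem follows. Assume $M \geq 1$, and put $G_t = G_M$ for $t > M$. All the windows are contained in $\{0, \ldots, 2M\}$.

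 \emph{The epochs.} In a track, the epochs that are not aborted have disjoint windows, each with more than $\delta Z$ times. So, their values $Z$ add up to $O(M/\delta)$. During an aborted epoch $X$ falls by more than $Z/2$, while the total increase of $X$ is at most $M$. So, the values $Z$ of the aborted epochs add up to at most $2M$, and there are at most $2bM$ such epochs. By Lemma~\ref{lem:kernel}, the updates of the balancers, the kernels, and the queues take $\poly\cdot M$ steps. This settles the small orders.

 \emph{Loose rounds.} For a large order, call \emph{round} an execution of Lines \ref{it:check}--\ref{it:move} that reaches Line~\ref{it:move}, and let $R$ be the number of rounds. The helper chosen in Line~\ref{it:help} can only advance during that line. Thus, the number of steps is at most
 \begin{equation}\label{eq:steps}
  (p^2 + O(p))R + \poly\cdot M .
 \end{equation}
 A round is \emph{loose} if some balancer is loose at its beginning, and \emph{tight} otherwise. Condition on the slots, and add the potentials given by Lemma~\ref{lem:balancer} for the $p$ balancers, with $\zeta = \eta/(2p^2)$. The expected decrease of this sum is at least $-p\zeta$ in a tight round, and at least $\eta/2 - p\zeta$ in a loose round. The sum is nonnegative, and the updates increase it by at most $\poly\cdot M$. Consequently, $\E R_{\rm loose} \leq \poly\cdot M + \E R/p$, and
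 \begin{equation}\label{eq:rounds}
  (1 - 1/p)\,\E R \leq \E R_{\rm tight} + \poly\cdot M .
 \end{equation}
 To avoid assuming that $\E R$ is finite, apply this argument to the first $N$ rounds and let $N$ tend to infinity.

 \emph{Steep slots.} Write $Q = Q_{s-1}$, so that $Q > (8C)^2$. Say that a slot $[\theta^-, \theta^+]$ is \emph{steep} at time $t$ if
 \[
  \ex_t(\theta^+) \geq \frac{f}{2C} \qquad\text{and}\qquad \ex_t(\theta^-) \geq \frac{Q}{8C}\,\ex_t(\theta^+) .
 \]
 If $j \geq 1$ slots are steep at the same time, then the monotonicity of the excess gives $Q^{j/2}f/(2C) \leq M \leq Q^2f$, so $j \leq 4$. Let $U_i$ be the set of times in $\{0, \ldots, 2M\}$ at which the slots of tracks $1, \ldots, i-1$ are all steep. Steepness depends only on the update sequence, thus
 \begin{equation}\label{eq:steep}
  \E|U_i| \leq (2M+1)(4/p^3)^{i-1} .
 \end{equation}
 Call an epoch of track $i$ \emph{relevant} if its whole window is contained in $U_i$. Every epoch of track $1$ is relevant.

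 \emph{Tight rounds run only helpers of relevant epochs.} Suppose that the helper of track $i$ is run in a tight round at time $t$, and write $e_j^\pm = \ex_t(\theta_j^\pm)$. Line~\ref{it:check} gave no answer and no balancer is loose, so every track $j$ has
 \[
  f \leq X_j < Ce_j^- \qquad\text{and}\qquad 0 < Z_j < 2Ce_j^- .
 \]
 Let $j < i$. Its slot is to the left of the slot of track $i$, hence $e_j^+ \geq e_i^- > f/C$. Its helper is idle with answer \texttt{sparse}, so Lemma~\ref{lem:kernel}(a) gives
 \[
  e_j^+ < Z_j/Q < 2Ce_j^-/Q .
 \]
 Every time $t'$ in the current window of track $i$ satisfies $|t' - t| \leq \delta Z_i \leq 2\delta Ce_i^- \leq e_j^+/2$. The excess changes by at most $1$ per update. Therefore, $\ex_{t'}(\theta_j^+)$ lies between $e_j^+/2$ and $2e_j^+$, while $\ex_{t'}(\theta_j^-) \geq e_j^-/2$. It follows that the slot of track $j$ is steep at time $t'$, as required.

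 Let $Y$ be the number of steps that the helpers of all the relevant epochs would take on their complete inputs. We have shown that $p^2R_{\rm tight} \leq Y$. When an epoch begins, both its relevance and the complete input of its helper are already determined, whereas the random bits of the helper are fresh. So, for the tracks $i < p$, induction applies conditionally on the past: a relevant epoch contributes to $Y$, in expectation, at most $T_{s-1}$ times the size of its complete input. By~(\ref{eq:input}), this size is at most
 \begin{equation}\label{eq:size}
  (1 + 1/p)D + \delta^2Z \leq 3\delta Z .
 \end{equation}

 \emph{The first track.} The values $D$ of the epochs that are not aborted add up to at most $w$, because their windows are disjoint. Those of the aborted epochs add up to at most $2\delta M$. The terms $\delta^2Z$ add up to $O(\delta M)$. Since $\delta \leq p^{-3}$, the total size for track $1$ is at most $(1 + O(1/p))w$.

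 \emph{The other tracks.} We claim that the values $\delta Z$ of the relevant epochs of track $i$ add up to at most $5|U_i|$. Those that are not aborted contribute at most $|U_i|$, again by disjointness. For the others, fix a maximal interval $J$ of $U_i$, and consider the aborted epochs whose windows lie in $J$. The first of them begins with $X = Z < |J|/\delta$, and $X$ increases by at most $|J|$ during $J$. Each of them lowers $X$ by more than $Z/2$. Hence, their values $\delta Z$ add up to at most $2\delta(|J|/\delta + |J|) \leq 4|J|$, which proves the claim.

 By (\ref{eq:steep}) and~(\ref{eq:size}), the expected total size for tracks $2, \ldots, p-1$ is $O(M/p^3) = O(w/p)$. The relevant helpers of track $p$ receive at most $15|U_p|/\varepsilon$ updates. As $\log_2 n \leq 2^p$, their expected number of steps is
 \[
  O\big(p^7\,2^{4p}\,(4/p^3)^{p-1}M\big) = O(M).
 \]
 Altogether, $\E Y \leq (1 + O(1/p))\,T_{s-1}w + O(M)$. Together with (\ref{eq:steps}) and~(\ref{eq:rounds}), this proves~(\ref{eq:rec}).
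\end{proof}

\begin{corollary}\label{cor:threshold}
 There is a data structure with $(\varepsilon^{-1}\log\log n)^{O(1)}$ expected amortized update time that, after each update, either provides a set of density at least $(1-3\varepsilon)\Delta$, to be listed on request, or asserts that $\rho(G) < (1+\varepsilon)\Delta$. Its answers are always correct.
\end{corollary}

\begin{proof}
 Use a detector of order $s_*$ and tolerance $\varepsilon\Delta \geq \varepsilon^2$, which accepts $2n^2$ updates. After every $n^2$ updates, replace it with a new detector and insert the current edges.
\end{proof}

\section{Applications}
\label{sec:applications}

We first combine detectors for several values of $\Delta$ so as to approximate $\rho(G)$. The approximation is then used to orient the graph, and the orientation is used to examine neighborhoods. All the structures of this section take $O(n)$ time to initialize.

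\subsection{Densest Subgraph and Arboricity}

There are $\Theta(\varepsilon^{-1}\log n)$ possible values of $\rho(G)$, up to a factor $1+\varepsilon$, and we cannot afford one detector for each of them. We reduce their number by sampling the edges, as McGregor et al.~\cite{MTVV} do for streams.

\begin{theorem}\label{thm:main}
 Let $0 < \varepsilon < 1$, and let $c$ be a constant. There is a data structure that processes edge insertions and deletions, chosen by an oblivious adversary, in $(\varepsilon^{-1}\log\log n)^{O(1)}$ expected amortized time. It maintains a number $\hat\rho$, and it can list a vertex set $S$ in $O(|S| + \log n) + (\varepsilon^{-1}\log\log n)^{O(1)}$ time. At each time, with probability at least $1 - n^{-c}$, both $\hat\rho$ and the density of $S$ are within a factor $1+\varepsilon$ of $\rho(G)$.
\end{theorem}

\begin{proof}
 It is enough to obtain the ratio $1 + O(\varepsilon)$ when $1/\varepsilon$ is a large integer. Let $\tau = 3(c+3)\varepsilon^{-2}\ln n$. Each inserted edge draws a geometric rank, and $G^i$ is formed by the edges of rank at least $i$, for $0 \leq i \leq \lceil\log_2 n\rceil$. So, $G^0 = G$, and each edge is in $G^i$ independently with probability $2^{-i}$. Write $d_i(S)$ for the density of $S$ in $G^i$. By the Chernoff bound,
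 \begin{equation}\label{eq:sample}
  |d_i(S) - 2^{-i}d_0(S)| \leq \varepsilon\max\{2^{-i}d_0(S), \tau\}
 \end{equation}
 fails with probability at most $2\exp(-\varepsilon^2\tau|S|/3)$. Hence, at a given time, it holds for all $i$ and $S$ with probability at least $1 - n^{-c}$.

 On each $G^i$, apply Corollary~\ref{cor:threshold} with $\Delta = \varepsilon\lceil(1+\varepsilon)^j\rceil$, for $j = 0, 1, \ldots$, up to the first value that is at least $3\tau$. These are $O(\varepsilon^{-1}\log(\tau/\varepsilon))$ structures. Let $a_i$ be the largest $\Delta$ for which a set is provided, or $0$ if there is none. That set has density at least $(1-3\varepsilon)a_i$ in $G^i$. Since a graph with an edge has $\rho \geq 1/2$,
 \[
  (1 - O(\varepsilon))\min\{\rho(G^i), 3\tau\} \leq a_i \leq (1 + O(\varepsilon))\rho(G^i).
 \]
 Let $i$ be the largest index with $a_i \geq \tau$, or $0$ if there is none. We output $\hat\rho = 2^ia_i$ and the set provided for $a_i$. If $G$ has no edges, we output any vertex.

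 Assume~(\ref{eq:sample}). Then $i$ is not the last index, because $\rho(G) \leq n$. From $a_{i+1} < \tau$ we obtain $2^{-i}\rho(G) \leq (2 + O(\varepsilon))\tau$, thus $\rho(G^i) \leq 3\tau$. Therefore, $a_i$ and $d_i(S)$ approximate $\rho(G^i)$ within a factor $1 + O(\varepsilon)$. If $i = 0$, we are done. Otherwise $a_i \geq \tau$, and the error in~(\ref{eq:sample}) is at most $3\varepsilon\tau$ for every set, so the approximation carries over to $G$.

 An update affects an initial segment of the graphs $G^i$, of constant expected length. The sorted list of the indices with $a_i \geq \tau$ changes only in that segment. The ranks are independent of the random bits of the detectors, so Corollary~\ref{cor:threshold} gives the update time.
\end{proof}

By~(\ref{eq:arb}), the same structure approximates the arboricity.

\begin{corollary}
 With the update time and probability of Theorem~\ref{thm:main}, one can maintain a number between $\alpha(G)$ and $(1+\varepsilon)\alpha(G) + 3/2$.
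\end{corollary}

\subsection{Orientations that Follow the Arboricity}

The rule of~\cite{BF} reverses all the edges that leave a vertex whose outdegree exceeds a fixed bound. We let the bound vary with $\hat\rho$.

\begin{theorem}\label{thm:orientation}
 Against an oblivious adversary, an orientation can be maintained in $(\log\log n)^{O(1)}$ expected amortized time per update so that, at each time $t$, its maximum outdegree is $O(\alpha(G_t))$ with probability at least $1 - n^{-c}$.
\end{theorem}

\begin{proof}
 Assume $c \geq 2$. By Theorem~\ref{thm:main} and a rescaling, we can maintain an estimate that satisfies $\rho(G_t) \leq \hat\rho \leq 2\rho(G_t)$ with the stated probability. Orient each new edge arbitrarily. After each update, while some vertex has outdegree greater than $64\hat\rho$, reverse all its outgoing edges. Stop if more than $n^2$ edges have been reversed for this update. With the vertices kept in buckets by outdegree, each reversal takes $O(1)$ time.

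 For the analysis, divide the updates into phases of length $n^2$. Regard each phase as a sequence of $M \leq 2n^2$ updates that first inserts the edges already present. By Lemma~\ref{lem:core}, there are numbers $x_j \in [2^j, 2^{j+1}]$, for $j \geq 0$, with $\sum_j x_j\nu(x_j) \leq 2M$. Let the \emph{class} of an edge be the least $j$ for which it is $x_j$-outer. Edges change class at most $2M$ times. The edges of class $j$ form a graph of density at most $x_j$, and they exist only when $\rho(G_t) \geq 2^{j-1}$. Apply Lemma~\ref{lem:offline} to each class, with $\xi = 1$. We obtain fractional orientations $y_t$ with loads at most $16\rho(G_t)$ and variation $O(M(\log\log n)^2)$.

 As a potential, take the sum over the edges of the fraction that $y_t$ gives to their heads. It lies between $0$ and $m$, and the updates of a phase increase it by $O(M(\log\log n)^2)$. When the estimate is correct, reversing the $d$ outgoing edges of a vertex decreases it by at least $d - 32\rho(G_t) \geq d/2$. So these reversals are paid for, and the limit of $n^2$ is not exceeded. An incorrect estimate costs $O(n^2)$ in time and in potential, which is $O(1)$ in expectation. Finally, a correct estimate gives outdegree at most $128\rho(G_t) \leq 128\alpha(G_t)$.
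\end{proof}

\subsection{Replacing the $h$-Index with the Arboricity}

The $h$-graph data structure of~\cite{LSS} takes $O(h)$ time for an edge update or an adjacency query. It takes $O(dh)$ time to insert or remove a vertex $v$ of degree $d$, or to build the subgraph $G[N(v)]$ induced by its neighbors. Its bounds in terms of the arboricity apply when the whole graph is built, traversed, or dismantled once. We obtain such bounds for arbitrarily mixed operations.

\begin{corollary}
 Let $\alpha$ denote the current arboricity. For every sequence of operations fixed in advance, a graph can be maintained with the following expected costs:
 \begin{itemize}
  \item $(\log\log n)^{O(1)}$ amortized time to insert or remove an edge,
  \item $(d+1)(\log\log n)^{O(1)}$ amortized time to insert or remove a vertex of degree $d$,
  \item $O(\alpha + 1)$ time for an adjacency query, and
  \item $O(d\alpha + 1)$ time to build $G[N(v)]$ for a vertex $v$ of degree $d$.
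 \end{itemize}
\end{corollary}

\begin{proof}
 Keep the adjacency lists and the orientation of Theorem~\ref{thm:orientation}. A vertex is inserted or removed one edge at a time. To test an adjacency, scan the edges that leave the two vertices. To build $G[N(v)]$, mark the neighbors of $v$ and scan the edges that leave each of them.
\end{proof}

For instance, the algorithm of~\cite{LSS} that recognizes diamond-free graphs under vertex updates builds $G[N(v)]$ and then takes time linear in its size. Its cost per operation goes from $O(dh)$ to $(d+1)\big(O(\alpha) + (\log\log n)^{O(1)}\big)$ expected amortized time.

\end{document}
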